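\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Def}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\warr}{\rightharpoonup}
\newcommand{\res}{\,\llcorner\,}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title{\bf Anisotropic Brakke flows as limits of a non-monotone
  thresholding scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

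\begin{document}
\maketitle

\begin{abstract}
  We study the thresholding scheme proposed by Bonnetier, Bretin and
  Chambolle for anisotropic mean curvature flow. Unless the anisotropy
  is ellipsoidal, its kernel changes sign, so the scheme has no
  comparison principle and was only known to be consistent. We prove
  that it converges for every smooth, strictly convex norm, in every
  dimension and for any number of phases, without assuming that the
  energies converge. Along subsequences, the limit is a partition
  transported by an anisotropic Brakke flow with quantized
  multiplicity. For two phases it follows that the scheme converges to
  the level set flow whenever the latter does not fatten. The proof
  adapts a comparison with half-spaces, used by Muratov, Novaga and
  Simon for a non-local energy, to the stress tensor of the scheme.
\end{abstract}

\tableofcontents

\section{Introduction}

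When a polycrystal is annealed, its grain boundaries move so as to
lower an interfacial energy that depends both on the adjacent grains
and on the orientation of the interface. For a partition into phases
$\Omega_1,\dots,\Omega_P$, a basic model for this energy is
\begin{align}\label{eq:sharp}
  \sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}\phi(\nu_{ij})\dd\Hd .
\end{align}
Here $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$ is the
interface between two phases, $\nu_{ij}$ is its unit normal,
$\sigma_{ij}>0$ is a surface tension, and $\phi$ is a norm on $\R^d$.
With the natural choice of mobility, the gradient flow of
\eqref{eq:sharp} moves each interface with the normal velocity
\begin{align}\label{eq:law}
  v=-\phi(\nu)\dv\big(\nabla\phi(\nu)\big),
\end{align}
while the forces balance at the junctions.

A widely used way to compute such flows is the thresholding scheme of
Merriman, Bence and Osher \cite{MBO}. One convolves the characteristic
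functions of the phases with a kernel and then reassigns every point
to the most favorable phase. For two phases and the heat kernel,
convergence was proved by Evans \cite{Evans} and by Barles and
Georgelin \cite{BG}. Ishii, Pires and Souganidis \cite{IPS} extended
this to non-negative anisotropic kernels. These proofs rest on the
comparison principle, which restricts the anisotropy: Elsey and
Esedo\u{g}lu \cite{EE} showed that a non-negative kernel can only
produce a Wulff shape that is a zonoid, and in three dimensions many
Wulff shapes are not. Comparison can be retained for all norms if the
convolution is replaced by a nonlinear diffusion, see Chambolle and
Novaga \cite{CN}, but one then loses the simplicity of the method.

Bonnetier, Bretin and Chambolle \cite{BBC} proposed to keep the
convolution and to use, for the time step $h$, the kernel whose Fourier
transform is
\begin{align}\label{eq:BBC}
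  e^{-h\phi(k)^2}.
\end{align}
This choice is explicit and is available for every norm. However, the
kernel decays only algebraically, and it changes sign unless $\phi^2$
is a quadratic form. (A non-negative kernel with this transform would
have finite variance, which forces $\phi^2$ to be $C^2$ at the origin.)
The scheme was shown in \cite{BBC} to be consistent with
\eqref{eq:law}. As far as we know, its convergence has remained open,
even for two phases.

Here we prove convergence for every smooth, strictly convex norm, in
all dimensions and for any number of phases. The limit solves
\eqref{eq:law} in the sense of Brakke \cite{Brakke}, its multiplicity
is a sum of surface tensions, and the phases move with the velocity of
the Brakke flow. For two phases we obtain convergence to the viscosity
solution in the absence of fattening, which is the conclusion
previously available for non-negative kernels.

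The starting point is an idea from the work of Muratov, Novaga and Simon
\cite{MNS} on a static problem, which in turn builds on \cite{MS}. They
subtract from a non-local energy the contribution of the tangent
half-planes. The remainder is the integral of a non-negative quantity
that vanishes only for half-planes, and it therefore controls the
geometry of the set at the scale of the kernel. We show that one
component of the \emph{stress tensor} associated with \eqref{eq:BBC} has
a representation of the same kind, even though the kernel has no sign.
This representation replaces the comparison principle.

The variational study of thresholding began with Esedo\u{g}lu and Otto
\cite{EO}, who found its gradient flow structure and extended it to
unequal surface tensions. For energies with more general kernels, see
Esedo\u{g}lu and Jacobs \cite{EJ}. In the isotropic multiphase case,
Laux and Otto \cite{LO16,LO20} and Laux and Lelmi \cite{LL} proved
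convergence under the assumption that no energy is lost in the limit.
We make no such assumption. Other constructions of isotropic Brakke
flows that do not need it are due to Kim and Tonegawa \cite{KT},
Stuvard and Tonegawa \cite{ST}, Laux and Takasao \cite{LT}, and De
Gennaro and Stuvard \cite{DGS}. The anisotropic flow has recently been
treated through elliptic regularization by Antonini, De Rosa, Morini
and Stuvard \cite{ADMS}. None of these convergence results covers the
kernel \eqref{eq:BBC}.

A further obstacle is that anisotropic energies have no monotonicity
formula, the usual source of lower density bounds. For varifolds this
has now been overcome by the anisotropic Michael--Simon inequalities
of De Philippis and Pigati \cite{DP}, Firester and Tsiamis \cite{FT},
and De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}. We need a
version for diffuse interfaces and give a direct proof of it in Lemma
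\ref{lem:entropy}, without claiming the underlying principle as new.

Section \ref{sec:main} defines the scheme, states the results and
sketches the argument. The representation of the stress is derived in
Section \ref{sec:prelim}. Section \ref{sec:compact} describes the limit
at a fixed time, and Section \ref{sec:conv} identifies its evolution.
The decay of the kernels is verified in the appendix.

\section{Main results}\label{sec:main}

We work on the torus $\T=\R^d/\Z^d$ with $d\ge2$ and $P\ge2$ phases,
and identify functions on $\T$ with periodic functions on $\R^d$. The
following assumptions are in force throughout.
\begin{enumerate}
\item[(A1)] The norm $\phi$ is smooth on $\R^d\setminus\{0\}$ and its
  unit ball is strictly convex.
\item[(A2)] We have $\sigma_{ij}=\sigma_{ji}$, $\sigma_{ii}=0$ and
  $\sigma_{ij}\le\sigma_{il}+\sigma_{lj}$. Moreover,
  $\sum_{i,j}\sigma_{ij}c_ic_j<0$ whenever $c\ne0$ and $\sum_ic_i=0$.
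\end{enumerate}
Assumption (A2) is that of \cite{LO20}, except that the triangle
inequality need not be strict. It holds for equal surface tensions.
From (A1) we get, for $\nu\neq0$,
\begin{align}\label{eq:convex}
  |k\cdot\nabla\phi(\nu)|\le\phi(k),\qquad\text{with equality only if }
  k\in\R\nu .
\end{align}
We set
\begin{align*}
  V(k):=\phi(k)\nabla\phi(k),\qquad
  \Pi(\nu):=I-\frac{\nu\otimes\nabla\phi(\nu)}{\phi(\nu)},\qquad
  \Theta:=\Big\{\sum_{i<j}n_{ij}\sigma_{ij}:n_{ij}\in\{0,1,2,\dots\}\Big\},
\end{align*}
with $V(0)=0$. The map $V$ is odd, one-homogeneous and Lipschitz. Our
conventions are $(a\otimes b)_{ij}=a_ib_j$ and
$A:\nabla\xi=\sum A_{ij}\partial_j\xi_i$, and the divergence of a
matrix field is taken row by row.

Let $K$ be the kernel with
$\hat K(k)=\int K(z)e^{-ik\cdot z}\dd z=e^{-\phi(k)^2/2}$. For a time
step $h\in(0,\frac12)$ put $\eps:=\sqrt{2h}$, so that
$K_\eps:=\eps^{-d}K(\cdot/\eps)$ has the transform \eqref{eq:BBC}. A
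partition is described by the vector $\chi=(\chi_1,\dots,\chi_P)$ of
the characteristic functions of its phases. We fix an initial partition
$\chi^0$ into Borel sets of finite perimeter.

\begin{Def}
  Given $\chi^{n-1}$, the partition $\chi^n$ assigns each $x\in\T$ to
  a phase $i$ that minimizes
  \begin{align*}
    \sum_{j}\sigma_{ij}\,(K_\eps*\chi_j^{n-1})(x).
  \end{align*}
  Ties are broken in any Borel measurable way. For
  $t\in((n-1)h,nh]$ we let $\chi_h(t):=\chi^n$, and with
  $c_0:=\sqrt{\pi/2}$ we define the energy density
  \begin{align*}
    e_h:=\frac{c_0}{\eps}\sum_{i,j}\sigma_{ij}\,\chi_{h,i}\,
    K_\eps*\chi_{h,j}.
  \end{align*}
\end{Def}
\noindent For $P=2$ this is thresholding of $K_\eps*\chi_1^{n-1}$ at the
level $\frac12$, as in \cite{BBC}. The extension to several phases is
that of \cite{EO}. The density $e_h$ need not be non-negative.

Our notion of solution is the anisotropic counterpart of the one in
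\cite{ST}. Let $\mu_0$ be the energy measure
$\sum_{i<j}\sigma_{ij}\phi(\nu_{ij})\Hd\res\Sigma_{ij}$ of $\chi^0$.

\begin{Def}\label{def:flow}
  Let $\chi\in BV_{\rm loc}(\T\times(0,\infty))$ be a time-dependent
  partition and let $\mu=\mu_t\dd t$ be a non-negative Radon measure on
  $\T\times[0,\infty)$. We call $(\chi,\mu)$ an anisotropic Brakke flow
  of partitions starting from $\chi^0$ if the following holds.
  \begin{enumerate}[i)]
  \item For a.e.\ $t$ there are a countably $(d-1)$-rectifiable set
    $M_t$ with unit normal $\nu$ and a function
    $\theta:M_t\to\Theta\setminus\{0\}$ such that
    \begin{align*}
      \mu_t=\theta\,\phi(\nu)\,\Hd\res M_t,\qquad
      \theta\,\Hd\res M_t\ge\sum_{i<j}\sigma_{ij}\Hd\res\Sigma_{ij}(t).
    \end{align*}
  \item There is a vector field $H\in L^2(\mu)$, parallel to $\nu$,
    such that
    \begin{align}\label{eq:H}
      \int\Pi(\nu):\nabla\xi\dd\mu=-\int H\cdot\xi\dd\mu
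      \qquad\text{for all }\xi\in C^1_c(\T\times[0,\infty);\R^d).
    \end{align}
  \item For all non-negative $\zeta\in C_c^1(\T\times[0,\infty))$ we have
    \begin{align}\label{eq:brakke}
      -\int\zeta(\cdot,0)\dd\mu_0\le
      \int\Big(\partial_t\zeta+V(H)\cdot\nabla\zeta-\zeta\,\phi(H)^2\Big)\dd\mu .
    \end{align}
  \item We have $|\nabla_{x,t}\chi|\ll\mu$ and
    $\partial_t\chi_i+V(H)\cdot\nabla\chi_i=0$ as measures for all
    $i$. The trace of $\chi$ at $t=0$ is $\chi^0$.
  \end{enumerate}
\end{Def}
\noindent On a smooth interface,
$H=-\phi(\nu)^{-1}\dv(\nabla\phi(\nu))\,\nu$, so $V(H)\cdot\nu$ is the
velocity \eqref{eq:law}. The absence of a singular part in \eqref{eq:H}
expresses the balance of forces at junctions. If $\sigma_{ij}=1$ for
$i\ne j$, then i) says that the varifolds are integral. Property iv)
prevents the phases from vanishing suddenly, which \eqref{eq:brakke}
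alone would allow.

\begin{thm}\label{thm:main}
  Every sequence of time steps $h\to0$ has a subsequence along which
  $\chi_h\to\chi$ in $L^1_{\rm loc}(\T\times[0,\infty))$ and
  $e_h(t)\dd x\warr\mu_t$ for a.e.\ $t>0$, where $(\chi,\mu)$ is an
  anisotropic Brakke flow of partitions starting from $\chi^0$.
\end{thm}

To compare this with the results for monotone schemes, recall that the
level set equation
\begin{align}\label{eq:levelset}
  \partial_t\Psi=\phi(\nabla\Psi)\,\nabla^2\phi(\nabla\Psi):\nabla^2\Psi
\end{align}
has a unique continuous viscosity solution for every initial datum
$\Psi^0\in C(\T)$, see \cite{CGG,Giga}.

\begin{cor}\label{cor:level}
  If $\chi_i^0=1$ a.e.\ on $\{\Psi^0>0\}$, then every limit in Theorem
  \ref{thm:main} satisfies $\chi_i=1$ a.e.\ on $\{\Psi>0\}$. In
  particular, let $P=2$, let $\chi_1^0=1$ on $\{\Psi^0>0\}$ and
  $\chi_1^0=0$ on $\{\Psi^0<0\}$, and suppose that $\{\Psi=0\}$ is a
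  null set in $\T\times(0,t_*)$ for some $t_*<\infty$. Then, without
  passing to a subsequence,
  \begin{align*}
    \chi_{h,1}\to\mathbf 1_{\{\Psi>0\}}\qquad\text{in }
    L^1(\T\times(0,t_*))\text{ as }h\to0 .
  \end{align*}
\end{cor}
\noindent For $P\ge3$ we do not claim that the limit is unique, nor do
we exclude higher multiplicity. Crystalline norms, and norms that
differ from one interface to another, are not covered.

\subsection{Outline of the proof}

All quantities associated with the scheme are linear in the
\emph{variogram} $\gamma(z)$, the local cost of translating the
partition by $\eps z$. For a half-space with normal $\nu$ it is a
multiple of $|z\cdot\nu|$. In general it is subadditive and has a
non-negative spectral measure $W$. If $\phi(\nu)=1$ and
$a=\nabla\phi(\nu)$, we show that the stress tensor $T$ satisfies
\begin{align}\label{eq:repr}
  \begin{split}
  a\cdot T\nu&=\int_0^\infty\!\!\int_0^\infty(s+t)e^{-\frac{(s+t)^2}2}
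  \Big(\gamma(sa)+\gamma(ta)-\gamma((s+t)a)\Big)\dd s\dd t\\
  &\quad+c_0\int q_\nu(k)\dd W(k),
  \end{split}
\end{align}
where $q_\nu\ge0$ vanishes only on $\R\nu$. Both terms are
non-negative, and they vanish together only for half-space variograms
with normal $\nu$.

The first term is a finite-step version of the remainder in
\cite[Lemma 3.1]{MNS}. Indeed, let
$\gamma(z)=|\Omega\triangle(\Omega+z)|$ for a smooth bounded set
$\Omega$ with tangent half-spaces $H_-(y)$. Then for a.e.\ $t>0$,
\begin{align*}
  \lim_{s\downarrow0}\frac{\gamma(sa)+\gamma(ta)-\gamma((s+t)a)}{s}
  =2\int_{\partial\Omega}|\nu(y)\cdot a|\,
  \mathbf 1_{\Omega\triangle H_-(y)}(y+ta)\dd\Hd(y).
\end{align*}
That remainder is the right-hand side integrated over $t$ and over the
directions $a$ with an exponential weight. Here we use only the
direction $a=\nabla\phi(\nu)$, and the second term of \eqref{eq:repr}
accounts for the rest of the kernel.

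By \eqref{eq:repr}, a non-zero stress has rank at least $d-1$, while
the dissipation controls its divergence. These two facts give a lower
density bound, and hence rectifiability. On a rectifiable set the
normal stress vanishes, so \eqref{eq:repr} identifies the variogram.
Counting interfaces along lines then gives the quantization. Finally,
Brakke's inequality follows by comparing $\chi^{n+1}$ with a
deformation of $\chi^{n-1}$.

\section{Preliminaries and representation of the stress}\label{sec:prelim}

Let $S$ be the kernel with $\hat S=\hat K^{1/2}$, and write
$K_\eps u$, $S_\eps u$ for the convolutions. With
$\jb z:=(1+|z|^2)^{1/2}$, Appendix \ref{app} gives
\begin{align}\label{eq:decay}
  |\nabla^jK(z)|+|\nabla^jS(z)|\le C_j\jb z^{-d-2-j},\qquad j\ge0.
\end{align}
By (A2) and Schoenberg's criterion, there are affinely independent
points $p_1,\dots,p_P\in\R^{P-1}$ with $\sigma_{ij}=|p_i-p_j|^2$. We
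place the origin at their circumcenter, so that $|p_i|=R$, and encode a
partition by $u=\sum_i\chi_ip_i$. Since
$\sum_j\sigma_{ij}K_\eps*\chi_j=2R^2-2p_i\cdot K_\eps u$, the scheme
reads
\begin{align}\label{eq:max}
  u^n\cdot K_\eps u^{n-1}=\max_i\,p_i\cdot K_\eps u^{n-1}.
\end{align}
Equivalently, $u^n(x)$ is a point $p_i$ closest to $K_\eps u^{n-1}(x)$.

For any such map $u$ we define
\begin{align*}
  \gamma(x,z)&:=\frac1\eps|u(x+\eps z)-u(x)|^2,&
  \rho(x)&:=\int_{B_1}\gamma(x,z)\dd z,\\
  e(x)&:=c_0\int K(z)\gamma(x,z)\dd z,&
  N(x)&:=c_0\int\nabla^2K(z)\gamma(x,z)\dd z,
\end{align*}
as well as the stress tensor, in the form introduced by Irving and
Kirkwood \cite{IK},
\begin{align*}
  T(x):=c_0\int\Big(2K(z)\gamma(x,z)\,I+\nabla K(z)\otimes z
  \int_0^1\gamma(x-s\eps z,z)\dd s\Big)\dd z .
\end{align*}
A superscript $n$ means that $u=u^n$. Because
$u(x)\cdot u(x+\eps z)=R^2-\frac\eps2\gamma(x,z)$, we have
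\begin{align}\label{eq:eN}
  e=\frac{2c_0}\eps\big(R^2-u\cdot K_\eps u\big),\qquad
  N=-2c_0\eps\,u\cdot\nabla^2K_\eps u,
\end{align}
and $e$ is the density from Section \ref{sec:main}. Let
$E(u):=\int_\T e\dd x$.

The triangle inequality in (A2) and the definition of $\gamma$ give
\begin{gather}
  \gamma(x,y+z)\le\gamma(x,y)+\gamma(x+\eps y,z),\qquad
  \gamma(x,-z)=\gamma(x-\eps z,z),\label{eq:tri}\\
  \iint\eta(y)\eta(y')\gamma(x+\eps y,y'-y)\dd y\dd y'
  =-\frac2\eps\Big|\int\eta(y)u(x+\eps y)\dd y\Big|^2\le0\label{eq:neg}
\end{gather}
for all $\eta\in C_c^\infty(\R^d)$ with $\int\eta=0$. For $|z|\le1$,
average the inequality
$\gamma(x,z)\le\gamma(x,y)+\gamma(x+\eps z,y-z)$ over
$y\in B_1\cap B_1(z)$. Cutting a general $z\ne0$ into
$\ell=\lceil|z|\rceil$ equal parts, we obtain
\begin{align}\label{eq:chain}
  \gamma(x,z)\le C\sum_{l=0}^{\ell}\rho\Big(x+\frac{l}{\ell}\eps z\Big).
\end{align}
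Plancherel's theorem gives $0\le\int_\T\rho\le CE(u)$, and so
\begin{align}\label{eq:lin}
  \int_\T\gamma(x,z)\dd x\le C\jb zE(u).
\end{align}

If $u$ is a fixed partition of finite perimeter, slicing along lines
parallel to $z$ (see \cite[Section 3.11]{AFP}) shows that
\begin{align}\label{eq:slice}
  \gamma(\cdot,z)\dd x\warr\sum_{i<j}\sigma_{ij}|z\cdot\nu_{ij}|\,
  \Hd\res\Sigma_{ij}\qquad\text{as }\eps\to0,
\end{align}
with masses bounded by that of the limit. The marginal of $K$ in the
direction $\nu$ is a Gaussian of variance $\phi(\nu)^2$, so
$c_0\int K(z)|z\cdot\nu|\dd z=\phi(\nu)$. Hence $e^0\dd x\warr\mu_0$
and $E_0:=\sup_hE(u^0)<\infty$. From now on, constants may depend on
$d$, $\phi$, $\sigma$ and $E_0$.

With $w^n:=u^n-u^{n-1}$, the dissipation identity of \cite{EO} is
\begin{align*}
  hD^n:=E(u^{n-1})-E(u^n)=\frac{2c_0}\eps\int_\T
  \big(2w^n\cdot K_\eps u^{n-1}+|S_\eps w^n|^2\big)\dd x .
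\end{align*}
The first term of the integrand is non-negative by \eqref{eq:max}.
Therefore
\begin{align}\label{eq:diss}
  E(u^n)\le E_0,\qquad\sum_{n\ge1}hD^n\le E_0,\qquad
  \|S_\eps w^n\|_{L^2}^2\le C\eps^3D^n .
\end{align}

The first lemma says that the stress is balanced up to a force
controlled by the dissipation, and that thresholding confines the
interface to a thin set. For a vector field $\psi$ we write
\begin{align*}
  b_\psi(v,v'):=\sum_j\int_\T v\cdot\partial_j\big(\psi_jK_\eps v'\big)\dd x .
\end{align*}

\begin{lemma}\label{lem:stress}
  Let $\psi$ be smooth. For every partition $u$ and every $n\ge1$,
  \begin{align}\label{eq:EL}
    \int_\T T:\nabla\psi\dd x=-\frac{4c_0}\eps b_\psi(u,u),\qquad
    b_\psi(u^n,u^{n-1})=0 .
  \end{align}
  There are functions $f$, $g$ and $\vartheta\ge0$, depending on $n$,
  with
  \begin{align}\label{eq:balance}
    \dv(T^n+gI)=f,\qquad|f|+\frac{|g|}\eps\le(\rho^n\vartheta)^{1/2},
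    \qquad\int_\T\vartheta\dd x\le CD^n .
  \end{align}
  Furthermore, $\rho^n$ vanishes outside a union of at most
  $C\eps^{1-d}$ balls of radius $2\eps$ in $\T$.
\end{lemma}

As $\eps\to0$, the shifts in \eqref{eq:tri} and \eqref{eq:neg}
disappear. This leads to the following class.

\begin{Def}
  A variogram is an even measurable function
  $\gamma:\R^d\to[0,\infty)$ such that $\gamma/\jb z$ is bounded,
  $\gamma(y+z)\le\gamma(y)+\gamma(z)$ for a.e.\ $(y,z)$, and
  $\iint\eta(y)\eta(y')\gamma(y'-y)\dd y\dd y'\le0$ for all
  $\eta\in C_c^\infty(\R^d)$ with $\int\eta=0$. It is normalized if
  $\int_{B_1}\gamma=1$. We set
  \begin{align*}
    e[\gamma]:=c_0\int K\gamma,\qquad
    N[\gamma]:=c_0\int\nabla^2K\,\gamma,\qquad
    T[\gamma]:=c_0\int(2KI+\nabla K\otimes z)\,\gamma .
  \end{align*}
\end{Def}

\begin{prop}\label{prop:repr}
  Every variogram agrees a.e.\ with a continuous function
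  \begin{align}\label{eq:LK}
    \gamma(z)=\gamma(0)+\int_{\R^d\setminus\{0\}}(1-\cos k\cdot z)\dd W(k),
  \end{align}
  where $W\ge0$ and $\int\min\{1,|k|^2\}\dd W<\infty$. Moreover, the
  following holds.
  \begin{enumerate}[i)]
  \item If $\phi(\nu)=1$ and $a=\nabla\phi(\nu)$, then $T=T[\gamma]$
    satisfies \eqref{eq:repr}, where $q_\nu\ge0$ is positive outside
    $\R\nu$.
  \item If $T[\gamma]\nu=0$ for some $\nu\ne0$, then $\gamma$ is a
    multiple of $|z\cdot\nu|$. For $\gamma=|z\cdot\nu|$,
    \begin{align}\label{eq:flat}
      e[\gamma]=\phi(\nu),\qquad
      N[\gamma]=\frac{\nu\otimes\nu}{\phi(\nu)},\qquad
      T[\gamma]=\phi(\nu)\Pi(\nu).
    \end{align}
  \item The set $\mathcal K:=\{T[\gamma]:\gamma\text{ is a normalized
      variogram}\}$ is compact and convex, and all its elements have
    rank at least $d-1$.
  \end{enumerate}
\end{prop}

We will also use the following standard fact twice.

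\begin{lemma}\label{lem:tangent}
  Let $F$ be an $\R^l$-valued Radon measure on an open subset of $\R^l$
  whose divergence is a Radon measure, and let $M$ be a $C^1$
  hypersurface. Then $\dd F/\dd|F|$ is tangent to $M$ at $|F|$-a.e.\
  point of $M$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:stress}]
  As in \eqref{eq:eN}, we have
  $u\cdot\nabla K_\eps u=\frac12\int\nabla K\,\gamma\dd z$. Hence
  \begin{align*}
    -\frac{4c_0}\eps b_\psi(u,u)=c_0\int_\T\int
    \Big(2K(z)\dv\psi(x)-\frac2\eps\nabla K(z)\cdot\psi(x)\Big)
    \gamma(x,z)\dd z\dd x .
  \end{align*}
  The substitution $(x,z)\mapsto(x+\eps z,-z)$ preserves $\gamma$, and
  $\nabla K$ is odd. We may thus replace $-2\psi(x)/\eps$ by
  $(\psi(x+\eps z)-\psi(x))/\eps=\int_0^1(z\cdot\nabla)\psi(x+s\eps z)\dd s$,
  which proves the first identity. The function in \eqref{eq:max} is
  Lipschitz. Wherever it is differentiable, its gradient is that of any
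  $p_i\cdot K_\eps u^{n-1}$ attaining the maximum, and so equals
  $u^n\cdot\nabla K_\eps u^{n-1}$. Therefore $b_\psi(u^n,u^{n-1})$ is
  the integral of a divergence and vanishes.

  Write $u=u^n$ and $w=w^n$, so that $b_\psi(u,u)=b_\psi(u,w)$. Let
  $\bar u$ be a standard mollification of $u$ on balls of radius
  $\eps$. Then $|u-\bar u|^2+\eps^2|\nabla\bar u|^2\le C\eps\rho^n$. In
  $b_\psi(u,w)$ we split $u=(u-\bar u)+\bar u$ and integrate the second
  part by parts. This gives \eqref{eq:balance} with
  \begin{align*}
    g=\frac{4c_0}\eps(u-\bar u)\cdot K_\eps w,\qquad
    f_j=\frac{4c_0}\eps\big((u-\bar u)\cdot\partial_jK_\eps w
    -\partial_j\bar u\cdot K_\eps w\big)
  \end{align*}
  and $\vartheta=C\eps^{-3}(|K_\eps w|^2+\eps^2|\nabla K_\eps w|^2)$.
  The bound on $\int\vartheta$ follows from \eqref{eq:diss}.

  Finally, let $\kappa:=\frac13\min_{i\ne j}|p_i-p_j|$ and let $A$ be
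  the set where $K_\eps u^{n-1}$ has distance at least $\kappa$ from all
  $p_i$. By continuity, $u^n$ is constant on every ball disjoint from
  $A$. Since $K_\eps u^{n-1}$ is $C/\eps$-Lipschitz, we have
  $|K_\eps u^{n-1}-u^{n-1}|\ge\kappa/2$ within distance $\eps/C$ of
  $A$. Plancherel's theorem gives
  $\|K_\eps u^{n-1}-u^{n-1}\|_{L^2}^2\le C\eps E_0$. Thus a maximal
  $\eps$-separated subset of $A$ has at most $C\eps^{1-d}$ points, and
  $\rho^n$ vanishes at distance more than $2\eps$ from them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:repr}]
  \textit{Step 1: The spectral representation.} Let $G_\delta$ be the
  Gaussian of covariance $\delta^2I$. The function $\gamma*G_\delta$ is
  continuous, even and conditionally negative definite. By the
  L\'evy--Khintchine formula \cite[\S18]{BF}, it is the sum of its value
  at $0$, a non-negative quadratic form, and an integral as in
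  \eqref{eq:LK} with a symmetric measure $W_\delta$. The quadratic form
  vanishes because $\gamma$ grows at most linearly. Taking Fourier
  transforms away from $k=0$ shows that
  $W_\delta=e^{-\delta^2|k|^2/2}W$ with $W$ independent of $\delta$.
  Let $\delta\to0$ along a sequence for which $(\gamma*G_\delta)(0)$
  converges. Monotone convergence gives \eqref{eq:LK} a.e., with a
  non-negative constant term. Integrating over $z\in B_1$ gives the
  bound on $W$, and hence continuity. The continuous representative is
  subadditive everywhere.

  \textit{Step 2: Prove i).} By \eqref{eq:decay} and Fubini's theorem,
  we may evaluate $e$, $N$ and $T$ under the integral in \eqref{eq:LK}.
  We have $T[1]=c_0I$, and for $\gamma_k(z):=1-\cos k\cdot z$,
  \begin{gather}\label{eq:symbols}
    \begin{gathered}
    e[\gamma_k]=c_0(1-\hat K(k)),\qquad
    N[\gamma_k]=c_0\hat K(k)\,k\otimes k,\\
    T[\gamma_k]=c_0\big((1-\hat K(k))I-\hat K(k)\,k\otimes V(k)\big).
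    \end{gathered}
  \end{gather}
  Since $\int_0^\infty(s+t)e^{-(s+t)^2/2}\dd t=e^{-s^2/2}$, the first
  term on the right-hand side of \eqref{eq:repr} equals
  \begin{align*}
    \int_0^\infty(2-r^2)e^{-r^2/2}\gamma(ra)\dd r .
  \end{align*}
  Its value is $c_0$ for $\gamma=1$ and
  $c_0(1-(1+\tau^2)e^{-\tau^2/2})$ for $\gamma=\gamma_k$, where
  $\tau:=k\cdot a$. As $a\cdot\nu=1$, identity \eqref{eq:repr} holds with
  \begin{align*}
    q_\nu(k):=(1+\tau^2)e^{-\tau^2/2}
    -\big(1+\tau\,V(k)\cdot\nu\big)e^{-\phi(k)^2/2}.
  \end{align*}
  By \eqref{eq:convex} we have $|V(k)\cdot\nu|\le\phi(k)$. Hence
  $q_\nu(k)\ge\beta(|\tau|)-\beta(\phi(k))$ for
  $\beta(s):=(1+|\tau|s)e^{-s^2/2}$. Now
  \begin{align*}
    \beta'(s)=(|\tau|-s-|\tau|s^2)e^{-s^2/2}<0\qquad\text{for }s>|\tau|,
  \end{align*}
  and $\phi(k)\ge|\tau|$ with strict inequality outside $\R\nu$, again
  by \eqref{eq:convex}.

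  \textit{Step 3: Prove ii) and iii).} If $T[\gamma]\nu=0$ and
  $\phi(\nu)=1$, both terms in \eqref{eq:repr} vanish. Thus $W$ is
  carried by $\R\nu$, which gives $\gamma(z)=\gamma((z\cdot\nu)a)$. Also,
  $r\mapsto\gamma(ra)$ is continuous and additive on $(0,\infty)$, and
  hence linear. This proves the first claim in ii). The values
  \eqref{eq:flat} follow from \eqref{eq:symbols} and
  \begin{align}\label{eq:abs}
    |z\cdot\nu|=\frac2\pi\int_0^\infty\gamma_{s\nu}(z)\frac{\dd s}{s^2}.
  \end{align}
  As in \eqref{eq:chain}, normalized variograms satisfy
  $\gamma\le C\jb z$. They therefore form a convex set that is weakly-$*$
  compact in $L^\infty_{\rm loc}$, and $T[\cdot]$ is continuous on it by
  \eqref{eq:decay}. By ii), the kernel of an element of $\mathcal K$
  cannot contain two independent vectors.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tangent}]
  Locally $M=\{G=0\}$ with $G\in C^1$ and $\nabla G\ne0$. Take
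  $\beta\in C_c^\infty(\R)$ with $\beta'(0)=1$ and a test function
  $\zeta$. Testing $\dv F$ with $\delta\zeta\beta(G/\delta)$ gives
  $\int\zeta\beta'(G/\delta)\nabla G\cdot\dd F=O(\delta)$. As
  $\delta\to0$, we obtain $\int_M\zeta\,\nabla G\cdot\dd F=0$.
\end{proof}

\section{Compactness}\label{sec:compact}

This section concerns single time slices. A sequence $u_\eps=u^n$, with
$\eps\to0$ and $n=n(\eps)\ge1$, is called \emph{admissible} if the
dissipations $D^n$ stay bounded and $e_\eps\dd x$ converges weakly to a
measure $\bar\mu$ on $\T$. The subscript $\eps$ marks the quantities
associated with $u_\eps$.

\subsection{Rectifiability}

We first have to exclude that the energy spreads over a set of
dimension larger than $d-1$. The next inequality, of logarithmic
Sobolev type, serves this purpose. It is a diffuse relative of the
estimates in \cite{DGPR,FT}. We prove it by monotonicity along the heat
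flow, in the spirit of Bennett, Carbery and Tao \cite{BCT}.

\begin{lemma}\label{lem:entropy}
  Let $\mathcal U$ be a compact convex set of $d\times d$ matrices of
  rank at least $d-1$. Let $m\ge0$ and $A$ be smooth and compactly
  supported in $\R^d$, with $A(x)\in m(x)\,\mathcal U$ for all $x$ and
  $\|m\|:=\int m>0$. Then for $0<\eps<r$ we have
  \begin{align*}
    \int m\log(\eps m)\le\|m\|\log\frac{\|m\|}{r^{d-1}}+C\|m\|
    +\eps^2\int_{\{m>0\}}\frac{|\nabla m|^2}m
    +Cr^2\int_{\{m>0\}}\frac{|\dv A|^2}m,
  \end{align*}
  where $C$ depends only on $\mathcal U$.
\end{lemma}

The stress of a partition satisfies this hypothesis after averaging at
a large multiple of the scale $\eps$. Because $K$ decays slowly, the
averaging kernel needs heavy tails. Let $\omega$ be the probability
density proportional to $\jb x^{-d-1/2}$ and let
$\omega_r:=r^{-d}\omega(\cdot/r)$. By Proposition \ref{prop:repr}, we can
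fix a compact convex neighborhood $\mathcal U$ of $\mathcal K$
consisting of matrices of rank at least $d-1$.

\begin{lemma}\label{lem:average}
  There is $L\ge1$ such that for every $\eps$ and every partition $u$,
  the functions $m:=\omega_{L\eps}*\rho$ and $A:=\omega_{L\eps}*T$
  satisfy $A(x)\in m(x)\,\mathcal U$ for all $x$.
\end{lemma}

We will combine these lemmas with the following published result.

\begin{thm}[Arroyo-Rabasa, De Philippis, Hirsch, Rindler
  {\cite[Proposition 3.1]{ADHR}}]\label{thm:ADHR}
  Let $F$ be an $\R^{d\times d}$-valued Radon measure on an open subset
  of $\R^d$ whose divergence is a Radon measure. Suppose that
  $\dd F/\dd|F|$ has rank at least $d-1$ at $|F|$-a.e.\ point. Then the
  restriction of $|F|$ to the set of points with
  $\limsup_{r\to0}r^{1-d}|F|(B_r(x))>0$ is absolutely continuous with
  respect to $\Hd\res M$ for a countably $(d-1)$-rectifiable set $M$.
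\end{thm}

\begin{prop}\label{prop:rect}
  For every admissible sequence there are a countably
  $(d-1)$-rectifiable set $M$ with unit normal $\nu$ and a function
  $\theta>0$ such that $\bar\mu=\theta\phi(\nu)\Hd\res M$ and
  \begin{align}\label{eq:limvar}
    \Big(\int J(z)\gamma_\eps(\cdot,z)\dd z\Big)\dd x\warr
    \Big(\int J(z)|z\cdot\nu|\dd z\Big)\,\theta\,\Hd\res M
  \end{align}
  whenever $|J|\le C\jb z^{-d-2}$. Furthermore,
  $T_\eps\dd x\warr\Pi(\nu)\bar\mu$ and
  $N_\eps\dd x\warr\phi(\nu)^{-2}\nu\otimes\nu\,\bar\mu$.
\end{prop}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
  Let $f:=\dv A$, and let $m_\tau$, $A_\tau$, $f_\tau$ be the images of
  $m$, $A$, $f$ under $e^{\tau\Delta}$. For $\tau>0$ put
  \begin{align*}
    U:=\frac{A_\tau}{m_\tau},\qquad X:=\nabla\log m_\tau,\qquad
    \Lambda:=|\nabla U|+\frac{|f_\tau|}{m_\tau}.
  \end{align*}
  By convexity $U\in\mathcal U$. The function $m_\tau$ has Gaussian
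  decay, while $X$, $U$ and their derivatives grow at most
  polynomially. This justifies the integrations by parts below.

  \textit{Step 1: Bound $\Lambda$.} A direct computation gives
  $(\partial_\tau-\Delta)(|A_\tau|^2/m_\tau)=-2m_\tau|\nabla U|^2$. By
  the Cauchy--Schwarz inequality,
  $\int|f_\tau|^2/m_\tau\le\int|f|^2/m$. Hence
  \begin{align}\label{eq:carleson}
    \int_0^{r^2}\!\!\int m_\tau\Lambda^2\dd x\dd\tau
    \le C\|m\|+2r^2\int\frac{|f|^2}m .
  \end{align}

  \textit{Step 2: Reduce $X$ to a single direction.} From
  $f_\tau=m_\tau(\dv U+UX)$ we get $|UX|\le C\Lambda$. Let
  $s_1\le s_2$ be the two smallest singular values of $U$, and choose
  $c>0$ with $s_2\ge4c$ on $\mathcal U$. Let $\beta:\R\to[0,1]$ be
  smooth, equal to $1$ on $(-\infty,c]$ and to $0$ on $[2c,\infty)$.
  Define $\mathbf n$ as $\beta(s_1)$ times a unit eigenvector of $U^TU$
  for the eigenvalue $s_1^2$. This eigenvalue is simple where $s_1<3c$.
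  So $\mathbf n$ is locally smooth up to a choice of sign, with
  $|\nabla\mathbf n|\le C\Lambda$. All expressions below are even in
  $\mathbf n$.

  Where $s_1\ge c$, we have $|X|\le C\Lambda$. Where $s_1<c$, the field
  $\mathbf n$ has unit length, $(\mathbf n\cdot\nabla)\mathbf n$ is
  orthogonal to $\mathbf n$, and the component of $X$ orthogonal to
  $\mathbf n$ is bounded by $|UX|/s_2\le C\Lambda$. In both cases,
  \begin{align}\label{eq:onedir}
    |X|^2\le(\mathbf n\cdot X)^2+C\Lambda^2,\qquad
    |X\cdot(\mathbf n\cdot\nabla)\mathbf n|\le C\Lambda^2 .
  \end{align}

  \textit{Step 3: Estimate the Fisher information.} The field
  $Y:=\mathbf n\dv\mathbf n-(\mathbf n\cdot\nabla)\mathbf n$ has the
  divergence $(\dv\mathbf n)^2-\operatorname{tr}((\nabla\mathbf n)^2)$,
  which is bounded by $C\Lambda^2$. Since $m_\tau X=\nabla m_\tau$, two
  integrations by parts give
  \begin{align*}
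    \int m_\tau(\mathbf n\cdot X)^2
    &=-\int m_\tau\Big(\mathbf n\otimes\mathbf n:\nabla X
      +X\cdot Y+2X\cdot(\mathbf n\cdot\nabla)\mathbf n\Big)\\
    &=\int m_\tau\Big(-\mathbf n\otimes\mathbf n:\nabla X
      +\dv Y-2X\cdot(\mathbf n\cdot\nabla)\mathbf n\Big).
  \end{align*}
  The function $e^{|x|^2/4\tau}m_\tau(x)$ is the Laplace transform of a
  positive measure and hence log-convex. Thus
  $\nabla X\ge-\frac1{2\tau}I$. With \eqref{eq:onedir} we obtain
  \begin{align}\label{eq:fisher}
    \int m_\tau|X|^2\le\frac{\|m\|}{2\tau}+C\int m_\tau\Lambda^2 .
  \end{align}

  \textit{Step 4: Integrate in $\tau$.} We have
  $\frac{\dd}{\dd\tau}\int m_\tau\log m_\tau=-\int m_\tau|X|^2$. On
  $(0,\eps^2)$ we use $\int m_\tau|X|^2\le\int|\nabla m|^2/m$, and on
  $(\eps^2,r^2)$ we use \eqref{eq:fisher} and \eqref{eq:carleson}. This
  gives
  \begin{align*}
    \int m\log m\le\int m_{r^2}\log m_{r^2}+\|m\|\log\frac r\eps+C\|m\|
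    +\eps^2\int\frac{|\nabla m|^2}m+Cr^2\int\frac{|f|^2}m .
  \end{align*}
  Since $m_{r^2}\le\|m\|r^{-d}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:average}]
  We use two properties of the weight: $|\nabla\omega|\le C\omega$, and
  $\omega_r*\omega_{r'}\le C\omega_{r'}$ for $r\le r'$. To see the
  second, take $r'=1$. It is clear for $|x|\le1$. For $|x|>1$ we have
  $\omega(x-y)\le C\omega(x)$ if $|y|\le|x|/2$, and
  $\omega_r(y)\le C\omega(x)$ otherwise.

  We may assume that $u$ is not a.e.\ constant, so that $m>0$. Fix $x$
  and let
  \begin{align*}
    \Gamma(y,z):=\frac{(\omega_{L\eps}*\gamma(\cdot,z))(x+\eps y)}{m(x)} .
  \end{align*}
  Then $\int_{B_1}\Gamma(0,z)\dd z=1$ and
  \begin{gather}
    e^{-C|y|/L}\,\Gamma(0,z)\le\Gamma(y,z)\le e^{C|y|/L}\,\Gamma(0,z),
    \label{eq:slow}\\
    \frac{A(x)}{m(x)}=c_0\int\Big(2K(z)\Gamma(0,z)I+\nabla K(z)\otimes z
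    \int_0^1\Gamma(-sz,z)\dd s\Big)\dd z.\label{eq:Aoverm}
  \end{gather}
  The function $m$ changes by a bounded factor over distances $\eps$.
  Hence \eqref{eq:chain} gives, for $s\in[0,1]$,
  \begin{align*}
    \Gamma(-sz,z)\le\frac{C\jb z}{m(x)}\int_{-1}^1m(x+r\eps z)\dd r
    \le C\jb ze^{C|z|/L}.
  \end{align*}
  The first of these inequalities implies
  \begin{align}\label{eq:tail}
    \int\jb z^{-d-\frac32}\,\Gamma(-sz,z)\dd z\le
    \frac C{m(x)}\int_0^1(\omega_{r\eps}*m)(x)\dd r\le C .
  \end{align}

  Suppose the lemma fails along a sequence $L\to\infty$, with $u$,
  $\eps$ and $x$ depending on $L$. A subsequence of $\Gamma(0,\cdot)$
  converges weakly-$*$ in $L^\infty_{\rm loc}$. By \eqref{eq:tri},
  \eqref{eq:neg} and \eqref{eq:slow}, the limit is a normalized
  variogram $\gamma_\infty$. By \eqref{eq:decay} and \eqref{eq:tail},
  the region $|z|>\ell$ contributes at most $C\ell^{-1/2}$ to
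  \eqref{eq:Aoverm}. Therefore
  $A(x)/m(x)\to T[\gamma_\infty]\in\mathcal K$, contradicting
  $A(x)/m(x)\notin\mathcal U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rect}]
  All the asserted limits are determined by $\bar\mu$, so we may pass to
  subsequences freely.

  \textit{Step 1: Construct the limiting variograms.} Let
  $\rho_\eps\dd x\warr\bar\rho$. By \eqref{eq:chain}, the measures
  $\gamma_\eps\dd x\dd z$ converge along a subsequence to a measure
  bounded by $C\jb z\dd\bar\rho\dd z$. We write it as
  $\gamma_x(z)\dd\bar\rho(x)\dd z$. Passing to the limit in
  \eqref{eq:tri} and \eqref{eq:neg}, tested with a countable dense
  family of functions, shows that $\gamma_x$ is a normalized variogram
  for $\bar\rho$-a.e.\ $x$. By \eqref{eq:lin} we may also test with
  $\zeta(x)J(z)$, where $\zeta$ is continuous and
  $|J|\le C\jb z^{-d-2}$, and the shifts in the definition of $T_\eps$
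  do not affect the limit. Hence
  \begin{align}\label{eq:limT}
    \bar\mu=e[\gamma_x]\,\bar\rho,\qquad
    T_\eps\dd x\warr F:=T[\gamma_x]\,\bar\rho .
  \end{align}
  By \eqref{eq:balance}, $\dv F$ is a finite measure. By Proposition
  \ref{prop:repr}, $|F|$ is comparable to $\bar\rho$ and the density of
  $F$ has rank at least $d-1$.

  \textit{Step 2: Prove that $\bar\rho$ has positive upper density.} Let
  $m_\eps$ and $A_\eps$ be as in Lemma \ref{lem:average}. Then
  $m_\eps\dd x\warr\bar\rho$ and $\eps|\nabla m_\eps|\le Cm_\eps$. From
  \eqref{eq:balance} and the Cauchy--Schwarz inequality we get
  \begin{align*}
    |\dv A_\eps|^2\le Cm_\eps\,(\omega_{L\eps}*\vartheta_\eps).
  \end{align*}
  Let $x_l$ run through the centers of the balls in Lemma
  \ref{lem:stress} and their periodic copies. As $\eps\rho_\eps\le C$,
  we have $\eps m_\eps(x)\le C\sum_l\jb{(x-x_l)/\eps}^{-d-1/2}$. Fix
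  $\alpha<1$ with $\alpha(d+\frac12)>d$. Subadditivity of
  $s\mapsto s^\alpha$ then gives
  $\int_\T(\eps m_\eps)^\alpha\le C\eps$. Along a subsequence we
  therefore have
  \begin{align*}
    \big(m_\eps+\omega_{L\eps}*\vartheta_\eps
    +\eps^{-1}(\eps m_\eps)^\alpha\big)\dd x\warr\lambda
  \end{align*}
  for a finite measure $\lambda$ on $\T$.

  Let $x\in\spt\bar\rho$ and $r<\frac14$. Choose a cutoff
  $\eta\in C_c^\infty(B_{2r}(x);[0,1])$ with $\eta=1$ on $\bar B_r(x)$ and
  $|\nabla\eta|\le C/r$. We apply Lemma \ref{lem:entropy} to
  $\eta^2m_\eps$ and $\eta^2A_\eps$, and bound its left-hand side from
  below using $s\log s\ge-Cs^\alpha$. With
  $a_r:=\int\eta^2\dd\bar\rho$, the limit $\eps\to0$ gives
  \begin{align}\label{eq:density}
    -C\lambda(\bar B_{2r}(x))\le a_r\log\frac{a_r}{r^{d-1}} .
  \end{align}
  By Besicovitch's theorem, for $\bar\rho$-a.e.\ $x$ the ratios
  $\lambda(\bar B_r(x))/\bar\rho(\bar B_r(x))$ and
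  $r^d/\bar\rho(\bar B_r(x))$ stay bounded as $r\to0$. The second bound
  forces $\bar\rho(\bar B_{2r}(x))\le2^{d+1}\bar\rho(\bar B_r(x))$ along
  a sequence $r\to0$. Along it, $\lambda(\bar B_{2r}(x))\le C_xa_r$, and
  \eqref{eq:density} yields
  $\bar\rho(B_{2r}(x))\ge a_r\ge e^{-CC_x}r^{d-1}$.

  \textit{Step 3: Identify the variograms.} By Theorem \ref{thm:ADHR},
  $\bar\rho\ll\Hd\res M$ for a rectifiable set $M$. Cover $M$, up to a
  null set, by countably many $C^1$ hypersurfaces, and apply Lemma
  \ref{lem:tangent} to the rows of $F$. This gives
  $T[\gamma_x]\nu(x)=0$ for $\bar\rho$-a.e.\ $x$. By Proposition
  \ref{prop:repr}, $\gamma_x$ is then a positive multiple of
  $|z\cdot\nu(x)|$. This proves \eqref{eq:limvar}, once the part of $M$
  where $\theta=0$ is discarded. The remaining claims follow from
  \eqref{eq:flat} and \eqref{eq:limT}.
\end{proof}

\subsection{Quantization of the multiplicity}

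By \eqref{eq:limvar}, the triangle inequality is asymptotically an
equality along normal lines. We can therefore count the interfaces on
such a line by sampling the partition at spacing $\eps$. The balance of
the tangential stress then shows that this count does not oscillate
from line to line. For the last point we follow Allard's strong
constancy argument \cite{Allard}, see also \cite{DDG}.

\begin{prop}\label{prop:quant}
  In Proposition \ref{prop:rect} we have $\theta\in\Theta$ at
  $\Hd$-a.e.\ point of $M$. If in addition $u_\eps$ converges in $L^1$
  to a partition of finite perimeter with interfaces $\Sigma_{ij}$, then
  $\theta\Hd\res M\ge\sum_{i<j}\sigma_{ij}\Hd\res\Sigma_{ij}$.
\end{prop}

\begin{proof}
  \textit{Step 1: Blow up.} The functions $f_\eps$ in
  \eqref{eq:balance} are bounded in $L^1$, and $g_\eps\to0$ in $L^1$.
  Pass to a subsequence along which $|f_\eps|\dd x$ converges weakly. At
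  $\Hd$-a.e.\ $x_0\in M$, the limit has mass $O(r^{d-1})$ in
  $\bar B_r(x_0)$, and $\theta\Hd\res M$ has an approximate tangent
  plane with multiplicity $\theta_0:=\theta(x_0)$. Fix such a point, and
  choose orthonormal coordinates $x=(x',x_d)$ in which
  $\nu:=\nu(x_0)$ is the last basis vector.

  Replacing $u_\eps$ by $u_\eps(x_0+r\,\cdot)$ and $\eps$ by $\eps/r$
  multiplies $\gamma_\eps$, $T_\eps$, $g_\eps$ by $r$ and $f_\eps$ by
  $r^2$. A diagonal argument with $r\to0$ thus gives a sequence of
  partitions of $\R^d$, again indexed by $\eps\to0$, such that
  \begin{gather}
    \dv(T_\eps+g_\eps I)=f_\eps,\qquad f_\eps,g_\eps\to0
    \quad\text{in }L^1_{\rm loc},\label{eq:blowEL}\\
    \gamma_\eps\dd x\dd z\warr\theta_0|z_d|\,
    \big(\Hd\res\{x_d=0\}\big)\dd z .\label{eq:blowvar}
  \end{gather}
  For every ball $B$ and $s\in[0,1]$ we have
  \begin{align}\label{eq:dom}
    \int_B\gamma_\eps(x-s\eps z,z)\dd x\le C_B\jb z .
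  \end{align}
  This follows from \eqref{eq:chain} if $\eps|z|\le1$, and from
  $\gamma_\eps\le C/\eps$ otherwise.

  Next, average the inequality
  $|\gamma_\eps(x,z)-\gamma_\eps(x,z+y)|\le\gamma_\eps(x+\eps z,y)$ over
  $y\in B_\delta$, and let first $\eps\to0$ and then $\delta\to0$. This
  shows that \eqref{eq:blowvar} holds for every fixed $z$, as a
  convergence of measures in $x$. Non-negative functions that tend to
  zero weakly do so in $L^1_{\rm loc}$. Hence, for all $y\in\R^d$, all
  $z'\perp\nu$ and all $s,t>0$,
  \begin{gather}
    \gamma_\eps(\cdot+\eps y,z')\to0,\label{eq:horiz}\\
    \gamma_\eps(\cdot,s\nu)+\gamma_\eps(\cdot+\eps s\nu,t\nu)
    -\gamma_\eps(\cdot,(s+t)\nu)\to0\label{eq:vert}
  \end{gather}
  in $L^1_{\rm loc}$.

  \textit{Step 2: Reduce the stress to a scalar.} Let
  $\eta\in C_c^\infty((-2,2);[0,1])$ equal $1$ on $[-1,1]$, and let $B'$
  be the unit ball of $\R^{d-1}$. We write $\approx$ for equality up to
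  an error that tends to zero in $L^1(B')$. Define
  \begin{align*}
    \theta_\eps^r(x'):=\int\eta(x_d)\gamma_\eps(x,r\nu)\dd x_d,\qquad
    \theta_\eps:=\theta^1_\eps .
  \end{align*}
  Shifting $x_d$ by $O(\eps)$ in $\gamma_\eps$ changes such an integral
  by $O(\eps)$ in $L^1(B')$. Thus $\theta_\eps^{-r}\approx\theta^r_\eps$,
  and \eqref{eq:vert} gives
  $\theta_\eps^{s+t}\approx\theta_\eps^s+\theta_\eps^t$ for $s,t>0$. It
  follows that $\theta_\eps^r\approx|r|\theta_\eps$ for rational $r$.
  This extends to all $r$ because
  $\limsup_\eps\|\theta^s_\eps\|_{L^1(B')}\le Cs$ for $s>0$. For
  $z=z'+z_d\nu$, the triangle inequality gives
  \begin{multline*}
    |\gamma_\eps(x-s\eps z,z)-\gamma_\eps(x-s\eps z_d\nu,z_d\nu)|\\
    \le\gamma_\eps(x-s\eps z_d\nu,-sz')
    +\gamma_\eps(x+(1-s)\eps z_d\nu,(1-s)z').
  \end{multline*}
  By \eqref{eq:horiz} we conclude that
  $\int\eta(x_d)\gamma_\eps(x-s\eps z,z)\dd x_d\approx|z_d|\theta_\eps$
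  for all $z$ and $s\in[0,1]$. Dominated convergence, based on
  \eqref{eq:dom}, and \eqref{eq:flat} now give
  \begin{align}\label{eq:scalar}
    \int\eta(x_d)\,T_\eps(x)\dd x_d\approx\theta_\eps\,\phi(\nu)\Pi(\nu).
  \end{align}

  \textit{Step 3: Prove $\dist(\theta_\eps,\Theta)\approx0$.} For
  $\tau\in\R$ consider
  \begin{align*}
    Q(x',\tau):=\sum_{l\in\Z}\eta(\eps(l+\tau))\,
    \big|u_\eps(x',\eps(l+1+\tau))-u_\eps(x',\eps(l+\tau))\big|^2 .
  \end{align*}
  This function is $1$-periodic in $\tau$, with mean $\theta_\eps(x')$.
  The terms with $|\eps(l+\tau)|\le1$ add up to an element of $\Theta$.
  The integral of the others over $B'\times(0,1)$ is at most
  $\int_{B'\times\{1\le|x_d|\le2\}}\gamma_\eps(x,\nu)\dd x$, which tends
  to zero. So $\dist(Q,\Theta)\to0$ in $L^1(B'\times(0,1))$.

  Fix $s\in(0,1)$. Refine the sum $Q(x',\tau)$ by inserting the sample
  point $\eps(l+\tau+s)$ into its $l$-th term. By \eqref{eq:vert} with
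  $t=1-s$, this changes it by $o(1)$ in $L^1(B'\times(0,1))$. The same
  holds if we refine $Q(x',\tau+s)$ by inserting the points
  $\eps(l+1+\tau)$. The two refined sums have the same terms, with
  weights that differ by $O(\eps)$. By dominated convergence in $s$,
  \begin{align*}
    \int_{B'}\int_0^1|Q(x',\tau)-\theta_\eps(x')|\dd\tau\dd x'
    \le\int_0^1\!\!\int_{B'}\int_0^1|Q(x',\tau)-Q(x',\tau+s)|
    \dd\tau\dd x'\dd s\to0,
  \end{align*}
  which proves the claim.

  \textit{Step 4: Prove $\theta_\eps\to\theta_0$ in measure.} The first
  $d-1$ rows of $\Pi(\nu)$ are those of the identity. Multiply the
  corresponding equations in \eqref{eq:blowEL} by $\eta(x_d)$ and
  integrate in $x_d$. By \eqref{eq:scalar} we get
  \begin{align*}
    \nabla\theta_\eps=\dv X_\eps+Y_\eps\quad\text{in }B',\qquad
    X_\eps\approx0,\qquad\|Y_\eps\|_{L^1(B')}\le C .
  \end{align*}
  For $\zeta\in C_c^\infty(B')$ this gives
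  $\nabla(\zeta\theta_\eps)=\dv(\zeta X_\eps)+\tilde Y_\eps$, with
  $\tilde Y_\eps$ compactly supported and bounded in $L^1$. After a
  mollification that changes $\zeta\theta_\eps$ by $o(1)$ in $L^1$, we
  may assume that these functions are smooth. With the fundamental
  solution $\mathcal G$ of the Laplacian on $\R^{d-1}$, we then have
  \begin{align*}
    \zeta\theta_\eps=\nabla\mathcal G*\dv(\zeta X_\eps)
    +\nabla\mathcal G*\tilde Y_\eps .
  \end{align*}
  The first term tends to zero as a distribution. It also tends to zero
  in measure, by the weak $(1,1)$ estimate of Calder\'on and Zygmund.
  The second term is precompact in $L^1_{\rm loc}$, as
  $\nabla\mathcal G\in L^1_{\rm loc}$. Since $\theta_\eps\warr\theta_0$,
  its limit must be $\zeta\theta_0$. This proves the claim. As $\Theta$
  is closed, Step 3 gives $\theta_0\in\Theta$.

  \textit{Step 5: The lower bound.} We return to the original sequence
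  and argue as in \cite[Lemma A.2]{EO}. Let $\zeta\ge0$ be continuous,
  let $s>0$, and put $\zeta^s(x):=\sup_{B_s(x)}\zeta$ and
  $\ell:=\lfloor s/\eps\rfloor$. By \eqref{eq:tri},
  \begin{align*}
    \int_{B_1}\int_\T\zeta(x)\frac{|u_\eps(x+\ell\eps z)-u_\eps(x)|^2}{\ell\eps}
    \dd x\dd z\le\int_{B_1}\int_\T\zeta^s(x)\gamma_\eps(x,z)\dd x\dd z .
  \end{align*}
  Let $\eps\to0$ using \eqref{eq:limvar}, and then $s\to0$ using
  \eqref{eq:slice}. Dividing by $\int_{B_1}|z_1|\dd z$ gives the
  asserted inequality.
\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{The localized energy inequality}

Laux and Otto \cite{LO20} observed that thresholding solves a whole
family of localized minimization problems. We apply this observation to
the two-step density
\begin{align*}
  \bar e^{\,n}:=\frac{2c_0}\eps\big(R^2-u^n\cdot K_\eps u^{n-1}\big),
  \qquad n\ge1,
\end{align*}
whose integral is the classical Lyapunov function for threshold
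networks, cf.\ \cite{GO,EJ}. Put $\delta^n:=\eps^{1/2}(1+D^n)^{1/2}$.
By \eqref{eq:max} and \eqref{eq:diss},
\begin{align}\label{eq:ebar}
  \bar e^{\,1}\le e^0,\qquad
  \|\bar e^{\,n}-e^n\|_{L^1}\le\frac C\eps\|K_\eps w^n\|_{L^2}\le C\delta^n,
  \qquad\sum_{nh\le t}h\,\delta^n\le C(1+t)\eps^{1/2}.
\end{align}

The flux of energy involves the real operator $\nabla_\phi$ with the
Fourier symbol $iV(k)$. It is non-local unless $\phi^2$ is quadratic. We
compare it with differentiation along an auxiliary vector field $\psi$
by means of
\begin{align*}
  Z^n:=(\psi\cdot\nabla-\nabla\zeta\cdot\nabla_\phi)\,S_\eps u^n .
\end{align*}

\begin{lemma}\label{lem:discrete}
  Let $\zeta\ge0$ be a smooth function and let $\xi$, $\psi$ be smooth
  vector fields on $\T$. Then for $n\ge1$,
  \begin{align}\label{eq:discrete}
    \begin{split}
    \int_\T\zeta\,\frac{\bar e^{\,n+1}-\bar e^{\,n}}h\dd x
    &\le\int_\T\Big((T^n+T^{n-1}):\nabla(\zeta\xi)
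      +\zeta N^n:\xi\otimes\xi-T^n:\nabla\psi\Big)\dd x\\
    &\quad+C(\eps D^n)^{1/2}\|Z^n\|_{L^2}+C'\delta^n .
    \end{split}
  \end{align}
  Here $C$ is independent of $\zeta$, $\xi$, $\psi$, while $C'$ depends
  on bounds for finitely many of their derivatives.
\end{lemma}

Since the limiting variograms are those of half-spaces, $\psi$ can be
chosen so that $Z^n$ is small.

\begin{lemma}\label{lem:flux}
  We have $\eps\|Z^n\|_{L^2}^2\le C'$ for all $n$. Along an admissible
  sequence,
  \begin{align*}
    \eps\|Z^n\|^2_{L^2}\to\frac1{\sqrt{2\pi}}\int
    \frac{(\psi\cdot\nu-\nabla\zeta\cdot V(\nu))^2}{\phi(\nu)^2}\dd\bar\mu .
  \end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:discrete}]
  Write $u=u^n$, $w=w^n$ and $\delta=\delta^n$. Implicit constants may
  depend on $\zeta$, $\xi$, $\psi$.

  \textit{Step 1: Commutator estimates.} For $k,q\in2\pi\Z^d$ let
  $k':=k+q$. We call a symbol $\mathfrak s(k,q)$ negligible if
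  $|\mathfrak s|\le C\jb q^2\hat S(\eps k')$ for $\eps|q|\le1$, and
  $|\mathfrak s|\le C\jb q^2$ otherwise. Let $a$ be smooth and let $v$
  be bounded in $L^2$. For a negligible symbol, the Cauchy--Schwarz
  inequality in $k$, the rapid decay of $\hat a$, and \eqref{eq:diss}
  give
  \begin{align*}
    \sum_{k,q}\mathfrak s(k,q)\,\hat a(q)\,\overline{\hat w(k')}\cdot\hat v(k)
    =O\big(\|S_\eps w\|_{L^2}+\eps^2\big)=O(\eps\delta).
  \end{align*}
  The functions $\hat K$ and $\hat S$ are $C^{1,1}$, with
  $\nabla\hat K=-\hat KV$. Their derivatives of order $j\le2$ are
  bounded by $C\jb k^j\hat K$ and $C\jb k^j\hat S$, respectively. Also,
  $\jb{\kappa}^2\hat S(\kappa_1)\hat S(\kappa_2)\le C\hat S(\kappa)$
  whenever $\kappa_1,\kappa_2\in\bar B_1(\kappa)$. By Taylor's formula,
  the symbols
  \begin{gather*}
    \eps^{-2}\big(\hat K(\eps k)-\hat K(\eps k')\big)
    -q\cdot V(k)\hat S(\eps k)\hat S(\eps k'),\qquad
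    k\,\hat S(\eps k')\big(\hat S(\eps k')-\hat S(\eps k)\big),\\
    k'\hat K(\eps k)-k\hat K(\eps k'),\qquad
    \eps^2\,k\otimes k\,\hat K(\eps k)
  \end{gather*}
  are therefore negligible. In this order, they yield
  \begin{align}
    \int_\T w\cdot\big(\zeta K_\eps u-K_\eps(\zeta u)\big)
    &=-\eps^2\int_\T S_\eps w\cdot(\nabla\zeta\cdot\nabla_\phi)S_\eps u
      +O(\eps^3\delta),\label{eq:c1}\\
    b_\psi(u,w)&=-\int_\T S_\eps w\cdot(\psi\cdot\nabla)S_\eps u
      +O(\eps\delta),\label{eq:c2}\\
    b_{\zeta\xi}(w,w)&=O(\eps\delta),\label{eq:c3}\\
    \eps^2\int_\T\zeta\,w\cdot(\xi\otimes\xi:\nabla^2)K_\eps u
    &=O(\eps\delta).\label{eq:c4}
  \end{align}
  For \eqref{eq:c3}, note that the third symbol is, up to a factor $i$,
  that of $b_{\zeta\xi}(w,v)+b_{\zeta\xi}(v,w)$.

  \textit{Step 2: Compare $u^{n+1}$ with a deformation of $u^{n-1}$.}
  Let $\Phi$ be the flow of $\xi$ at time $2h=\eps^2$, and let
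  $\tilde u:=u^{n-1}\circ\Phi^{-1}$. By \eqref{eq:max},
  $u^{n+1}\cdot K_\eps u\ge\tilde u\cdot K_\eps u$ pointwise. The
  left-hand side of \eqref{eq:discrete} is thus at most
  $4c_0\eps^{-3}(I_1-I_2)$, where
  \begin{align*}
    I_1:=\int_\T\zeta\big(u\cdot K_\eps u^{n-1}-u^{n-1}\cdot K_\eps u\big),
    \qquad I_2:=\int_\T\zeta(\tilde u-u^{n-1})\cdot K_\eps u .
  \end{align*}
  The integral $I_1$ is the left-hand side of \eqref{eq:c1}. By
  \eqref{eq:EL} we have
  $\int T^n:\nabla\psi=-\frac{4c_0}\eps b_\psi(u,w)$. Hence
  \eqref{eq:c1} and \eqref{eq:c2} give
  \begin{align}\label{eq:I1}
    \frac{4c_0}{\eps^3}I_1=-\int_\T T^n:\nabla\psi
    +\frac{4c_0}\eps\int_\T S_\eps w\cdot Z^n+O(\delta).
  \end{align}
  By \eqref{eq:diss}, the middle term is at most
  $C(\eps D^n)^{1/2}\|Z^n\|_{L^2}$.

  \textit{Step 3: Expand $I_2$.} Let
  $\mathcal Lv:=\sum_j\partial_j(\xi_jv)$. A change of variables and
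  Taylor's formula in the time of the flow give
  \begin{align*}
    I_2=\int_\T u^{n-1}\cdot\Big(\eps^2\mathcal L+\frac{\eps^4}2\mathcal L^2\Big)
    (\zeta K_\eps u)+O\big(\eps^6\|\mathcal L^3(\zeta K_\eps u)\|_{L^1}\big).
  \end{align*}
  As $u$ takes finitely many values,
  $|u(x+\eps z)-u(x)|\le C\eps\gamma^n(x,z)$. So \eqref{eq:decay} and
  \eqref{eq:lin} imply $\|\nabla^jK_\eps u\|_{L^1}\le C\eps^{1-j}$ for
  $j=1,2,3$. Therefore
  \begin{align*}
    I_2=\eps^2b_{\zeta\xi}(u^{n-1},u)+\frac{\eps^4}2\int_\T\zeta\,u^{n-1}\cdot
    (\xi\otimes\xi:\nabla^2)K_\eps u+O(\eps^4).
  \end{align*}
  Since $b_{\zeta\xi}(u,u^{n-1})=0$, bilinearity gives
  \begin{align*}
    b_{\zeta\xi}(u^{n-1},u)=b_{\zeta\xi}(u,u)
    +b_{\zeta\xi}(u^{n-1},u^{n-1})-b_{\zeta\xi}(w,w).
  \end{align*}
  We apply \eqref{eq:EL} and \eqref{eq:c3} to the first term of $I_2$,
  and \eqref{eq:c4} and \eqref{eq:eN} to the second. The result is
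  \begin{align*}
    -\frac{4c_0}{\eps^3}I_2=\int_\T\Big((T^n+T^{n-1}):\nabla(\zeta\xi)
    +\zeta N^n:\xi\otimes\xi\Big)+O(\delta).
  \end{align*}
  Together with \eqref{eq:I1}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
  Write $u=u^n$ and $\eps Z^n=\sum_la_l\mathcal A_lu$. Here the $a_l$ are
  the components of $\psi$ and $-\nabla\zeta$. The operator
  $\mathcal A_l$ has the symbol $i\mathfrak a_l(\eps k)$, where the
  $\mathfrak a_l$ are the components of $k\hat S(k)$ and
  $V(k)\hat S(k)$. Since $\mathfrak a_l^2\le C(1-\hat K)$, we have
  $\|\mathcal A_lu\|_{L^2}^2\le C\eps$, which gives the uniform bound.

  The $\mathfrak a_l$ are Lipschitz. So the commutator of
  $\mathcal A_l^*$ with multiplication by a smooth function $a$ has norm
  at most $C\eps\sum_q|q||\hat a(q)|$ on $L^2$. Hence
  \begin{align*}
    \eps\|Z^n\|^2_{L^2}=\frac1\eps\sum_{l,l'}\int_\T a_la_{l'}\,
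    u\cdot\mathcal A_l^*\mathcal A_{l'}u+O(\eps^{1/2}).
  \end{align*}
  Define the even kernel $J_{ll'}$ by
  $\hat J_{ll'}=\mathfrak a_l\mathfrak a_{l'}$. It has integral zero,
  and $|J_{ll'}|\le C\jb z^{-d-2}$ by Appendix \ref{app}. As in
  \eqref{eq:eN}, we have
  $\eps^{-1}u\cdot\mathcal A_l^*\mathcal A_{l'}u=-\frac12\int J_{ll'}\gamma^n\dd z$,
  so that \eqref{eq:limvar} applies. By \eqref{eq:abs},
  \begin{align*}
    -\frac12\sum_{l,l'}a_la_{l'}\int J_{ll'}(z)|z\cdot\nu|\dd z
    =\frac1\pi\int_0^\infty\Big(\sum_la_l\mathfrak a_l(s\nu)\Big)^2\frac{\dd s}{s^2}
    =\frac{(\psi\cdot\nu-\nabla\zeta\cdot V(\nu))^2}{\sqrt{2\pi}\,\phi(\nu)} .
  \end{align*}
  Since $\theta\Hd\res M=\bar\mu/\phi(\nu)$, the claim follows.
\end{proof}

\subsection{Concluding arguments}

It remains to sum the discrete inequality in time and to follow the
phases. The formula for their velocity is obtained as in Mugnai and
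R\"oger \cite{MR} and in \cite{ST}. The corollary is an anisotropic
version of the avoidance principle for Brakke flows, see Ilmanen
\cite{Ilmanen} and Ambrosio and Soner \cite{AS}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  The subscript $h$ denotes piecewise constant interpolation in time, as
  for $\chi_h$. Subsequences are not relabeled.

  \textit{Step 1: Limits of the energy and the stress.} Take
  $\xi=\psi=0$ in \eqref{eq:discrete}. By Lemma \ref{lem:flux} and
  \eqref{eq:diss}, the positive variation of
  $t\mapsto\int\zeta\bar e_h(t)$ is bounded on bounded intervals,
  uniformly in $h$. By \eqref{eq:lin} and \eqref{eq:ebar}, these
  functions are also bounded in $L^1_{\rm loc}$. Hence they are
  precompact in $L^1_{\rm loc}(0,\infty)$. Using \eqref{eq:ebar} again
  and a countable dense set of $\zeta\ge0$, we find a subsequence with
  $e_h(t)\dd x\warr\mu_t$ for a.e.\ $t$.

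  By Fatou's lemma, $\liminf_hD_h(t)<\infty$ for a.e.\ $t$. For such $t$,
  Propositions \ref{prop:rect} and \ref{prop:quant} show that $\mu_t$ has
  the form required in Definition \ref{def:flow} i). The limits in
  Proposition \ref{prop:rect} depend only on $\mu_t$. Therefore, for
  every $\ell>0$, the whole sequence satisfies
  \begin{align*}
    \mathbf 1_{\{D_h(t)\le\ell\}}\big(T_h(t)\dd x-\Pi(\nu)\mu_t\big)\warr0
    \qquad\text{for a.e.\ }t .
  \end{align*}
  The masses of $T_h(t)$ are uniformly bounded, and the set
  $\{D_h>\ell\}$ has measure at most $E_0/\ell$. Hence
  $T_h\dd x\dd t\warr\Pi(\nu)\mu$. In the same way, the other limits in
  Proposition \ref{prop:rect} and Lemma \ref{lem:flux} hold after
  integration in time.

  \textit{Step 2: Mean curvature and Brakke's inequality.} Let
  $\zeta\ge0$, $\xi$ and $\psi$ be smooth and compactly supported in
  $\T\times[0,\infty)$. Insert their values at time $nh$ into
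  \eqref{eq:discrete}, multiply by $h$, and sum by parts over $n\ge1$.
  We use \eqref{eq:ebar}, the convergence $e^0\dd x\warr\mu_0$, Step 1,
  and the Cauchy--Schwarz inequality for the term with $Z^n$. This gives
  \begin{align}\label{eq:prebrakke}
    \begin{split}
    -\int\zeta(\cdot,0)\dd\mu_0
    &\le\int\Big(\partial_t\zeta+\Pi(\nu):\nabla(2\zeta\xi-\psi)
      +\zeta\frac{(\xi\cdot\nu)^2}{\phi(\nu)^2}\Big)\dd\mu\\
    &\quad+C\|\psi\cdot\nu-\nabla\zeta\cdot V(\nu)\|_{L^2(\mu)},
    \end{split}
  \end{align}
  with $C$ independent of the test functions.

  First take $\psi=0$ and a non-increasing $\zeta=\zeta(t)$ that equals
  $1$ at $t=0$ and on the support of $\xi$. Optimizing over multiples of
  $\xi$, we obtain
  \begin{align*}
    \Big(\int\Pi(\nu):\nabla\xi\dd\mu\Big)^2\le
    \mu_0(\T)\int\frac{(\xi\cdot\nu)^2}{\phi(\nu)^2}\dd\mu .
  \end{align*}
  By the Riesz representation theorem, \eqref{eq:H} holds with
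  $H=\kappa\nu$ for some $\kappa\in L^2(\mu)$. Now insert \eqref{eq:H}
  into \eqref{eq:prebrakke}, and let $\xi\to\phi(\nu)^2H$ and
  $\psi\to(\nabla\zeta\cdot V(\nu))\nu$ in $L^2(\mu)$. Since
  $\kappa^2\phi(\nu)^2=\phi(H)^2$ and $\kappa V(\nu)=V(H)$, we obtain
  \eqref{eq:brakke}. It extends to $C^1$ test functions by
  approximation.

  \textit{Step 3: Compactness of the phases.} Let
  $F\in C_c^\infty(\R^{P-1};\R^P)$ equal the $i$-th basis vector near
  $p_i$ for each $i$. Put
  \begin{align*}
    \tilde\chi^n:=F(S_\eps u^n),\qquad
    \tilde\rho^n:=\int\jb z^{-d-2}\gamma^n(\cdot,z)\dd z .
  \end{align*}
  Then $\|\tilde\rho^n\|_{L^1}\le C$, and by Step 1 the weak limit of
  $\tilde\rho_h\dd x\dd t$ is at most $C\mu$. By \eqref{eq:decay},
  $|S_\eps u^n-u^n|^2+\eps^2|\nabla S_\eps u^n|^2\le C\eps\tilde\rho^n$.
  As $\nabla F(u^n)=0$, it follows that
  \begin{gather*}
    |\tilde\chi^n-\chi^n|\le C\eps\tilde\rho^n,\qquad
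    |\nabla\tilde\chi^n|\le C\tilde\rho^n,\\
    \frac{|\tilde\chi^n-\tilde\chi^{n-1}|}h\le
    C(\tilde\rho^n)^{1/2}\,\frac{|S_\eps w^n|}{\eps^{3/2}}
    +C\frac{|S_\eps w^n|^2}{\eps^2}.
  \end{gather*}
  By \eqref{eq:diss}, $\tilde\chi_h$ is bounded in $BV(\T\times(0,t))$
  for every $t$, and
  $\|\chi^n-\chi^0\|_{L^1}\le C(nh)^{1/2}+C\eps$. Along a subsequence,
  $\chi_h$ therefore converges in $L^1_{\rm loc}$, and in $L^1(\T)$ for
  a.e.\ $t$, to a partition $\chi\in BV_{\rm loc}$ with initial trace
  $\chi^0$. Proposition \ref{prop:quant} gives the inequality in
  Definition \ref{def:flow} i). For non-negative test functions we also
  get
  \begin{align*}
    \int\zeta\dd|\nabla_{x,t}\chi|\le C\|\zeta\|_{L^1(\mu)}
    +C\|\zeta\|_{L^2(\mu)},
  \end{align*}
  so that $|\nabla_{x,t}\chi|\ll\mu$.

  \textit{Step 4: The velocity of the phases.} By \eqref{eq:brakke}, the
  distribution $\partial_t\mu+\dv(V(H)\mu)+\phi(H)^2\mu$ is
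  non-positive on $\T\times(0,\infty)$. Thus the space-time divergence of
  $(V(H),1)\mu$ is a Radon measure. By De Giorgi's structure theorem,
  $|\nabla_{x,t}\chi_i|$ is carried by countably many $C^1$
  hypersurfaces, to which $\nabla_{x,t}\chi_i$ is normal. By Lemma
  \ref{lem:tangent}, the vector $(V(H),1)$ is tangent to each of them
  $\mu$-a.e., and hence $|\nabla_{x,t}\chi_i|$-a.e. This gives
  $\partial_t\chi_i+V(H)\cdot\nabla\chi_i=0$ and completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:level}]
  Since $|\nabla_{x,t}\chi|\ll\mu$, the partition $\chi$ is locally
  constant outside $\spt\mu$. Let $O$ be the relatively open subset of
  $(\T\times[0,\infty))\setminus\spt\mu$ on which $\chi_i=1$. We show
  that the lower semicontinuous function $\mathbf 1_O$ is a viscosity
  supersolution of \eqref{eq:levelset}.

  \textit{Step 1: A consequence of Brakke's inequality.} Let $\eta$ be
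  smooth. Where $\nabla\eta\ne0$, set
  \begin{align*}
    a:=\frac{\nabla\eta\cdot\nabla\phi(\nu)}{\phi(\nabla\eta)},\qquad
    b:=\frac{\nu\cdot\nabla\phi(\nabla\eta)}{\phi(\nu)},\qquad
    Q:=\phi(\nabla\eta)^2(1-ab),
  \end{align*}
  and let $Q:=0$ elsewhere. By \eqref{eq:convex} we have $|a|,|b|\le1$,
  and hence $(a-b)^2\le2(1-ab)$. As $H$ is parallel to $\nu$,
  \begin{gather*}
    |V(H)\cdot\nabla\eta-H\cdot V(\nabla\eta)|
    =\phi(H)\phi(\nabla\eta)|a-b|\le\phi(H)\sqrt{2Q},\\
    \Pi(\nu):\big(V(\nabla\eta)\otimes\nabla\eta\big)=Q .
  \end{gather*}
  For $\zeta=\eta_+^4$, Young's inequality thus gives
  \begin{align*}
    V(H)\cdot\nabla\zeta-\zeta\phi(H)^2\le
    8\eta_+^2Q+4\eta_+^3H\cdot V(\nabla\eta).
  \end{align*}
  Suppose that $\zeta$ has compact support and that
  $\int\zeta(\cdot,0)\dd\mu_0=0$. We apply \eqref{eq:brakke}, and then
  \eqref{eq:H} with $\xi=4\eta_+^3V(\nabla\eta)$. If $\nabla\eta\ne0$ on
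  $\spt\zeta\cap\spt\mu$, this gives
  \begin{align}\label{eq:avoid1}
    0\le\int\Big(\eta_+^3\big(\partial_t\eta
    -\Pi(\nu):\nabla[V(\nabla\eta)]\big)-\eta_+^2Q\Big)\dd\mu .
  \end{align}
  Without the condition on $\nabla\eta$, we mollify the Lipschitz map $V$
  in the definition of $\xi$ and obtain in the limit
  \begin{align}\label{eq:avoid2}
    0\le\int\eta_+^3\big(\partial_t\eta+C|\nabla^2\eta|\big)\dd\mu .
  \end{align}

  \textit{Step 2: The supersolution property.} Let $\mathbf 1_O-\eta$
  have a local minimum at $(x_0,t_0)$ with $t_0>0$. By the standard
  reduction of test functions, see \cite{BG} and \cite[Chapter 2]{Giga},
  it suffices to exclude the following two cases at this point:
  \begin{enumerate}[(a)]
  \item $\nabla\eta\ne0$ and
    $\partial_t\eta<\phi(\nabla\eta)\nabla^2\phi(\nabla\eta):\nabla^2\eta$;
  \item $\nabla\eta=0$, $\nabla^2\eta=0$ and $\partial_t\eta<0$.
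  \end{enumerate}
  Neither can occur where $\mathbf 1_O$ is locally constant. So
  $(x_0,t_0)\in\spt\mu$, and the restriction of $\eta$ to $\spt\mu$ has a
  local maximum there. Subtract a quartic term to make it strict, and add
  a constant so that $\eta(x_0,t_0)=\delta>0$. Within a fixed
  neighborhood, the set $\spt\mu\cap\{\eta\ge0\}$ shrinks to $(x_0,t_0)$
  as $\delta\to0$. We may therefore apply Step 1 after multiplying
  $\zeta$ and $\xi$ by a cutoff that equals $1$ near this set. Note that
  $\int\eta_+^3\dd\mu>0$.

  In case (b), this contradicts \eqref{eq:avoid2} for small $\delta$. In
  case (a), we use the identity
  \begin{align*}
    \Pi(\nabla\eta):\nabla[V(\nabla\eta)]
    =\phi(\nabla\eta)\nabla^2\phi(\nabla\eta):\nabla^2\eta,
  \end{align*}
  which follows from the homogeneity of $\phi$. By \eqref{eq:convex},
  $Q$ vanishes near $(x_0,t_0)$ only if $\nu$ is parallel to
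  $\nabla\eta$. By compactness, for each $\kappa>0$ we thus have
  $|\Pi(\nu)-\Pi(\nabla\eta)|\le\kappa+C_\kappa Q$ near this point. Fix
  $\kappa$ small. The integrand in \eqref{eq:avoid1} is then at most
  $-c\,\eta_+^3+(C\delta-1)\eta_+^2Q$, with $c>0$ and $C$ independent of
  $\delta$. This is a contradiction for small $\delta$.

  \textit{Step 3: Comparison.} Let $\Psi^0(x_0)>0$. Then $\chi_i^0=1$
  a.e.\ and $\mu_0=0$ on a small ball $B_r(x_0)$. Take
  $\eta=r^2-|x-x_0|^2-C_1t$ with $C_1$ large. By \eqref{eq:avoid2},
  $\mu(\{\eta>0\})=0$. So $\chi$ is constant on $\{\eta>0\}$, and its
  initial trace shows that $(x_0,0)\in O$.

  After multiplying $\Psi$ by a small positive constant, we therefore
  have $\Psi^0\le\mathbf 1_O(\cdot,0)$. The comparison principle for
  \eqref{eq:levelset} states that a bounded upper semicontinuous
  subsolution stays below a bounded lower semicontinuous supersolution if
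  it starts below it \cite{CGG,Giga}. Hence $\Psi\le\mathbf 1_O$, which
  is the first assertion.

  For $P=2$, apply this to $\Psi$ with $i=1$ and to $-\Psi$ with $i=2$.
  The latter is a solution because $\phi$ is even. Every subsequential
  limit of $\chi_{h,1}$ then equals $\mathbf 1_{\{\Psi>0\}}$ a.e.\ in
  $\T\times(0,t_*)$, so the whole family converges.
\end{proof}

\appendix

\section{Decay of the kernels}\label{app}

Let $\hat J$ be smooth away from the origin and rapidly decreasing at
infinity together with all its derivatives. Suppose that for some
polynomial $p$ and some $l\ge1$,
\begin{align*}
  |\nabla^j(\hat J-p)(k)|\le C_j|k|^{l-j}\qquad\text{for }0<|k|\le1
  \text{ and all }j\ge0 .
\end{align*}
Up to a Schwartz function, $\hat J$ is then a sum of dyadic pieces
supported where $|k|\sim2^{-i}$, $i\ge0$. Integration by parts bounds the
inverse Fourier transform of the $i$-th piece by
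$C2^{-i(d+l)}\jb{2^{-i}z}^{-d-l-1}$. Summing over $i$ gives
$|J(z)|\le C\jb z^{-d-l}$.

The function $\hat K-1$ is the product of the two-homogeneous function
$\phi^2$ and a smooth function of $\phi^2$. So the hypothesis holds for
$J=K$ with $l=2$, and for the derivatives of $K$ of order $j$ with
$l=2+j$. The same is true for $S$, which proves \eqref{eq:decay}. The
symbols $\hat J_{ll'}$ in the proof of Lemma \ref{lem:flux} are products
of $\hat K$ with two-homogeneous functions, so they satisfy the
hypothesis with the exponent $2$.

\end{document}
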